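# A sharp bound for Wahl singularities on rational surfaces, and for rational homology balls when $b^+=1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(X,\omega)$ be a closed symplectic 4-manifold with $[\omega]=K_X$. We prove that if the Milnor fibre of a Wahl singularity of length $\ell$ embeds symplectically in $X$, then $\ell\le 6K_X^2+2$. This settles the case $b^+=1$, left open by Evans and Smith. It also gives a linear bound for T-singularities on stable surfaces, including rational ones, answering a problem of Rana, Reyes and Urzúa. For $K^2=1,2,3,4$ we construct smoothable rational surfaces attaining the bound.

## 1. Introduction

A *T-singularity* is a Du Val singularity or a cyclic quotient singularity $\frac1{dn^2}(1,dna-1)$, where $d\geq1$ and $0<a<n$ are coprime. These are the quotient singularities that occur on stable limits of surfaces of general type [KSB]. The *length* of such a singularity is the number of exceptional curves in its minimal resolution. When $d=1$ it is called a *Wahl singularity*. The Milnor fibre of its $\mathbb Q$-Gorenstein smoothing is then a Liouville domain $B_{n,a}$ with the rational homology of a ball.

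By Alexeev's boundedness theorem [A, AM], only finitely many T-singularities occur on stable surfaces with given $K^2$. It is a long-standing problem to bound them explicitly.

### Previous results

- Lee [L] proved $\ell\le400(K^2)^4$ for a Wahl singularity of length $\ell$ when the resolution has general type.
- Rana and Urzúa [RU] proved the optimal bound $r-d\le4K^2$ for a **non-rational** stable surface whose only singularity is a T-singularity of length $r$. Their inequality for rational surfaces involves the degree of the image of the exceptional divisor in a minimal model, which they do not bound explicitly.
- Figueroa, Rana and Urzúa [FRU] treated several singularities, again on **non-rational** surfaces.
- Evans and Smith [ES], building on Khodorovskiy [Kh], proved $\ell\le4K^2+7$ when $B_{n,a}$ embeds in a symplectic manifold with $[\omega]=K$ and $b^+>1$. As explained in [ReU, §3], work of H. Chen and Zhang together with [RU] improves this to $\ell\le4K^2+1$ whenever the rational blow-up is **not a rational surface**.

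The rational case includes most of the examples with $p_g=0$ tabulated in [SU]. Finding a bound in terms of $K^2$ in this case is Problem (2) of [ReU, §3]; see also the introduction of [FRU]. Evans and Smith write that "it would require new ideas to prove a bound when $b^+=1$". To my knowledge, even finiteness was unknown in that symplectic setting.

### New results

**Theorem A.** *Let $(X,\omega)$ be a closed connected symplectic 4-manifold with $[\omega]=K_X$ in $H^2(X;\mathbb R)$. Suppose that $B_{n,a}$ embeds symplectically in $X$, and let $\ell$ be the length of $\frac1{n^2}(1,na-1)$. Then*
$$\ell\le 6K_X^2+2 .$$

If $b^+(X)=1$, then $K_X^2=9-4b_1-b^-\le9$. In that case $\ell\le56$, independently of $X$.

**Theorem B.** *Let $W$ be a stable complex surface which either has only T-singularities or admits a $\mathbb Q$-Gorenstein smoothing. Every singularity $\frac1{dn^2}(1,dna-1)$ of $W$, of length $r$, satisfies*
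$$r-d\le 6K_W^2+1 .$$
*If $W$ is normal, the Cartier index of $K_W$ at every point is at most the Fibonacci number $f_{6K_W^2+4}$, where $f_1=f_2=1$.*

There is no restriction on the birational type of $W$ or on its number of singular points.

**Theorem C.** *For each $k\in\{1,2,3,4\}$ there is a $\mathbb Q$-Gorenstein smoothable rational surface $W$, with $K_W$ ample and $K_W^2=k$, whose only singularity is the Wahl singularity of length $6k+2$ with chain*
$$[\underbrace{2,\dots,2}_{2k+1},\,4k+4,\,\underbrace{2,\dots,2}_{4k-1},\,2k+3].$$
*The length bounds in Theorems A and B are therefore optimal for $K^2\le4$.*

This is the whole range of $K^2$ in which a rational surface with Wahl singularities and ample canonical class can have $H^2(T_W)=0$ [ReU, §4]. For $k=3,4$, the examples show that the Evans–Smith inequality is false when $b^+=1$. I do not know the optimal bound in the rational case for $5\le K^2\le9$.

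### The method

The starting idea comes from W. Chen's bound on the orders of periodic symplectomorphisms [C]. He bounds the isotropy of the quotient orbifold by studying how a Taubes canonical curve must pass through its singular points. When $b^+=1$ he uses instead a *bicanonical* curve, produced by wall-crossing. This requires a nonnegative orbifold Seiberg–Witten index, which he verifies for actions on a homology $\mathbb{CP}^2$.

For an orbifold with a Wahl point, the bicanonical index is always $2K^2>0$. We work on the resolution, where the corresponding class $D$ is effective and has $D^2=4K^2+1-\ell$. We determine its negative part, which has square $-\delta$ for an integer $\delta\geq0$. This gives $\ell\le4K^2+1+\delta$. A second wall-crossing gives $\delta\le2K^2+1$.

The rational blow-up and the generic almost complex structure are used as in [Kh, ES]. The configurations in Lemma 4 are the "long diagrams" of [RU], found here without choosing a minimal model. Adjoint classes $2K+C$ on rational surfaces are classical; see [KM].

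## 2. Preliminaries

### Wahl chains

Write $n^2/(na-1)=[b_1,\dots,b_\ell]$ as a Hirzebruch–Jung continued fraction. The resolution contains a chain of spheres $C_1,\dots,C_\ell$ with $C_i^2=-b_i$. Define $\alpha_i=1-t_i/n$ by requiring $(K+\sum\alpha_iC_i)\cdot C_j=0$ for all $j$.

All Wahl chains arise from $[4]$, for which $n=2$ and $t=(1)$, by the following operations ([KSB, Proposition 3.11], [FRU, §2]):

| Operation | New chain | New $t$ | New $n$ |
|---|---|---|---|
| L | $[2,b_1,\dots,b_\ell+1]$ | $(n,t_1,\dots,t_\ell)$ | $n+t_\ell$ |
| R | $[b_1+1,\dots,b_\ell,2]$ | $(t_1,\dots,t_\ell,n)$ | $n+t_1$ |

By induction,
$$\sum(b_i-2)=\ell+1,\qquad 0<\alpha_i<1,\qquad \alpha_1+\alpha_\ell=1,\qquad n\le f_{\ell+2}. \tag{1}$$

If $\ell\ge2$, we orient the chain so that $b_1=\dots=b_s=2<b_{s+1}$ with $s\ge1$. Undoing L exactly $s$ times shows that
$$b_\ell=s+4\ \text{ if }\ell=s+1,\qquad b_\ell=s+2\ \text{ if }\ell>s+1. \tag{2}$$

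### The rational blow-up

We use standard symplectic gluing. A concave contact boundary component can be closed off by any strong filling of that contact manifold, after rescaling the filling and inserting a piece of the symplectization.

Let $X$ be as in Theorem A and put $k=K_X^2=[\omega]^2$, a positive integer. The boundary of $B_{n,a}$ is the link of the singularity with its canonical contact structure. Another strong filling of this link is a neighbourhood $V$ of the exceptional chain in the minimal resolution, with a Kähler form that is flat near $\partial V$. Replace $B_{n,a}$ by $V$. This gives a closed symplectic manifold $(Y,\omega_Y)$ containing $C_1,\dots,C_\ell$. Write $K=K_Y$, and identify homology with cohomology.

The link is a rational homology sphere. Hence $b_1(Y)=b_1(X)$, and there is an orthogonal decomposition
$$H^2(Y;\mathbb R)=H^2(X;\mathbb R)\oplus\langle C_1,\dots,C_\ell\rangle .$$
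The second summand is negative definite, so the formula $K^2=2e+3\sigma$ gives
$$K^2=k-\ell. \tag{3}$$

Since $[\omega]=K_X$, the classes $K$ and $[\omega_Y]$ have the same component $P$ in the first summand. Thus
$$P=K+\sum\alpha_iC_i=[\omega_Y]+\sum c_iC_i,\qquad P\cdot C_i=0,\qquad P\cdot K=P^2=k .$$
Every $c_i$ is positive, because the $C_i$ have positive area and the inverse of the matrix $(-C_i\cdot C_j)$ has positive entries.

Choose an $\omega_Y$-compatible almost complex structure $J$ that is the given integrable one on a small closed neighbourhood of the chain, and is generic elsewhere. We use the following terms.

- A *curve* is an irreducible closed $J$-holomorphic curve.
- A class is *effective* if it is a nonnegative integral combination of curves, possibly zero.
- A class is *nef* if it pairs nonnegatively with every curve.

Positivity of intersections [MS] has two consequences that we use repeatedly. An effective class is nef as soon as it pairs nonnegatively with its own components. A curve pairing negatively with an effective class is one of its components and has negative square.

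**Lemma 1.** *Let $A$ be a curve other than the $C_i$. Then $P\cdot A>0$. If $A^2<0$, then $A$ is an embedded sphere with $A^2=K\cdot A=-1$.*

*Proof.* We have $P\cdot A=\omega_Y(A)+\sum c_i\,C_i\cdot A>0$. In particular $A\not\subset V$, so $A$ is regular by genericity of $J$. If $g$ is its geometric genus, nonnegativity of the index gives $g-1-K\cdot A\ge0$. The adjunction inequality then gives
$$A^2\ge2g-2-K\cdot A\ge g-1.$$
If $A^2<0$, then $g=0$ and both inequalities are equalities. ∎

### Seiberg–Witten input

We use two standard consequences of the work of Taubes [T] and Li–Liu [LL1–LL3]. Both hold for every compatible $J$. See [Z, §2.1 and the proofs of Lemma 2.1 and Proposition 2.3].

**(SW1)** If $Y$ is neither rational nor a blow-up of a ruled surface, then $2K$ is effective.

**(SW2)** Suppose $Y$ is rational. Let $A$ be an integral class such that $A\cdot(A-K)=2q\ge0$ and $K-A$ is not effective. Then $A$ has an effective representative through any $q$ given points.

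In (SW2), wall-crossing shows that one of the Seiberg–Witten invariants of $A$ and $K-A$ is nonzero. Taubes' theorem rules out $K-A$ and supplies the representative of $A$.

**Lemma 2.** *Either $Y$ is rational or $2K$ is effective.*

*Proof.* By (SW1), we need only exclude a (possibly blown-up) ruled surface over a curve of genus $g\ge1$. Its fibre class is nonzero, has square zero, and is orthogonal to every sphere $C_i$. We would therefore have $b^+(X)=1$, $b^-(X)\ge1$ and $b_1(X)=2g$. Then $k=9-8g-b^-(X)\le0$, a contradiction. ∎

## 3. Proof of Theorem A

We may assume $\ell\ge2$. Put
$$B=C_{s+1}+\dots+C_\ell,\qquad D=2K+B .$$
By (1), $K\cdot B=\ell+1$. Since $B$ is a chain of spheres, $B^2=-2-K\cdot B=-\ell-3$. Together with (3), this gives
$$D^2=4k+1-\ell,\qquad D\cdot(D-K)=D\cdot(K+B)=2k. \tag{4}$$

Write $\mathbf 1(\cdot)$ for the indicator of a condition. Then
$$D\cdot C_h=\begin{cases}0,&h<s,\\ 1,&h=s,\\ b_h-2-\mathbf 1(h=s+1)-\mathbf 1(h=\ell),&h>s.\end{cases} \tag{5}$$
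By (2) and $b_{s+1}\geq3$, all these numbers are nonnegative, and $D\cdot C_\ell\ge s-1$.

### Step 1. The bicanonical curve

**Lemma 3.** *The class $D$ is effective. If $N$ is effective and nef, with $N^2>0$ and $K\cdot N<0$, then $D\cdot N>0$.*

*Proof.* If $2K$ is effective, then so is $D$, and no such $N$ exists. By Lemma 2 we may therefore suppose that $Y$ is rational.

The class $P$ is nef and $P\cdot(K-D)=-k<0$, so $K-D$ is not effective. By (4) and (SW2), $D$ has an effective representative through any given point.

Each homology class contains at most one curve of negative square, so there are countably many such curves. Choose the point outside all of them. The resulting representative has a component $A$ with $A^2\ge0$. Both $A$ and $N$ have positive area and $b^+(Y)=1$, so the light cone lemma gives $A\cdot N>0$. Since $N$ is nef, $D\cdot N>0$. ∎

If $D$ is nef, then $D^2\ge0$, and (4) gives $\ell\le4k+1$. Assume from now on that $D$ is not nef.

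### Step 2. The curves on which $D$ is negative

**Lemma 4.** *There is exactly one curve $E$ with $D\cdot E<0$. It is a $(-1)$-sphere, and $D\cdot E=-1$. There are indices $j\le s<m$ such that*
$$E\cdot C_j=E\cdot C_m=1,\qquad E\cdot C_h=0\quad(h\ne j,m).$$
*Moreover $j\in\{1,s\}$, and if $j=1$ then $m<\ell$.*

*Proof.* Let $E$ be a curve with $D\cdot E<0$. By (5) it is not one of the $C_i$. Since $D$ is effective, $E^2<0$, so $E$ is a $(-1)$-sphere by Lemma 1. From $D\cdot E=-2+B\cdot E$ we get $B\cdot E\le1$. On the other hand, $P\cdot E>0$ says that
$$\sum\alpha_i\,C_i\cdot E>1. \tag{6}$$
In particular $E\cdot\sum C_i\ge2$.

Suppose that $E\cdot(C_1+\dots+C_s)\ge2$. Let $i\le i'$ be the smallest and largest indices in $\{1,\dots,s\}$ of curves meeting $E$. Put
$$N=E+C_i+\dots+C_{i'} .$$
Then $N\cdot E\ge1$, and $N\cdot C_h\ge0$ for $i\le h\le i'$. So $N$ is nef and $N^2>0$. But $K\cdot N=-1$ and $D\cdot N\le D\cdot E+1\le0$, contrary to Lemma 3.

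It follows that $E\cdot(C_1+\dots+C_s)=E\cdot B=1$. This defines $j$ and $m$ and gives $D\cdot E=-1$. The case $(j,m)=(1,\ell)$ contradicts (6), because $\alpha_1+\alpha_\ell=1$.

If $1<j<s$, the class
$$N=2E+2C_j+C_{j-1}+C_{j+1}$$
is orthogonal to each of its components, so it is nef. But $D\cdot N\le-2+1<0$, which is impossible since $D$ is effective.

Finally, suppose that $E'\ne E$ is another curve with $D\cdot E'<0$. Let $j'\le s$ be its corresponding index; by symmetry we may assume $j\le j'$. The class
$$N=E+C_j+\dots+C_{j'}+E'$$
is nef and has $D\cdot N\le-2+1<0$, again a contradiction. ∎

### Step 3. The nef part of $D$

Put $\delta=s-j+1$, so that $\delta\in\{1,s\}$. Consider the chain
$$A_0=E,\quad A_1=C_j,\quad\dots,\quad A_\delta=C_s ,$$
and put $e_i=A_0+\dots+A_i$ for $0\le i\le\delta$. We have $e_i\cdot A_h=0$ for $h<i$, and $e_i\cdot A_i=-1$. The $e_i$ are therefore pairwise orthogonal, with $e_i^2=K\cdot e_i=-1$. Also
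$$B\cdot e_i=1\ \text{ and }\ D\cdot e_i=-1\quad(i<\delta),\qquad D\cdot e_\delta=0 .$$

Define
$$M=D-e_0-\dots-e_{\delta-1}.$$
Then $M\cdot e_i=0$ for $0\le i\le\delta$. Using (4), we obtain
$$M\cdot A_i=0\quad(0\le i\le\delta),\qquad M^2=4k+1-\ell+\delta,\qquad M\cdot(K+B)=2k. \tag{7}$$
For $h>s$ we have
$$M\cdot C_h=D\cdot C_h-\delta\,\mathbf 1(h=m). \tag{8}$$

**Lemma 5.** *The class $M$ is effective and nef.*

*Proof.* Put $D_i=D-\sum_{h<i}e_h$, and suppose that $D_i$ is effective for some $i<\delta$. We have $D_i\cdot A_i=-1$, and $D_i\cdot A_h=0$ for $h<i$. So $A_i$ is a component of $D_i$ and can be subtracted. For $h=i-1,\dots,0$ in turn,
$$(D_i-A_i-\dots-A_{h+1})\cdot A_h=-1,$$
so $A_h$ can also be subtracted. Thus $D_{i+1}$ is effective. By induction, $M=D_\delta$ is effective.

To prove nefness, we check all curves other than the $A_i$, which are covered by (7).

*The curves $C_h$ with $h<j$.* These exist only if $j=s>1$. Then $M=D-E$ and $M\cdot C_h=0$.

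*The curves $C_h$ with $h>s$ and $h\ne m$.* These are covered by (5) and (8).

*The curve $C_m$.* If $m=\ell$, Lemma 4 gives $j=s\ge2$ and $\delta=1$. Hence $M\cdot C_\ell\ge s-2\ge0$.

If $m<\ell$, suppose that $M\cdot C_m<0$, and put $N=C_m+e_0+\dots+e_\delta$. Then $N\cdot e_i=0$ for $i<\delta$, and $N\cdot e_\delta=\mathbf 1(m=s+1)$. So $N\cdot A_i\ge0$ for all $i$. By (5) and (8),
$$N\cdot C_m=-b_m+\delta+1+\mathbf 1(m=s+1)=-1-M\cdot C_m\ge0 .$$
Thus $N$ is nef. But $M\cdot N=M\cdot C_m<0$, contradicting the effectivity of $M$.

*A curve $A\ne E$ outside the Wahl chain.* Suppose that $M\cdot A<0$. Then $A^2<0$, so $A^2=-1$ by Lemma 1. By Lemma 4, $D\cdot A\ge0$. Hence $A\cdot A_i\ge1$ for some $i<\delta$. The class $N=A+e_i$ pairs nonnegatively with $A,A_0,\dots,A_i$, so it is nef. But $M\cdot N=M\cdot A<0$, a contradiction. ∎

Lemma 5 gives $M^2\ge0$. By (7),
$$\ell\le4k+1+\delta. \tag{9}$$

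### Step 4. A second adjoint class

**Lemma 6.** *We have $\delta\le2k+1$.*

*Proof.* We may assume $\delta>1$. Then $j=1$, $\delta=s$ and $m<\ell$. The configuration
$$Z=E+C_1+\dots+C_m$$
is a cycle of spheres, so $(K+Z)\cdot Z=0$.

If $Y$ is rational, apply (SW2) to $K+Z$. Its index is $(K+Z)\cdot Z=0$, and $K-(K+Z)=-Z$ has negative area. So $K+Z$ is effective. If $Y$ is not rational, $2(K+Z)$ is effective by Lemma 2. In both cases $M\cdot(K+Z)\ge0$.

By (7), $M$ is orthogonal to $E,C_1,\dots,C_s$. Since $M$ is nef and $m<\ell$,
$$0\le M\cdot(K+Z)=M\cdot(K+B)-\sum_{h>m}M\cdot C_h\le2k-M\cdot C_\ell .$$
Finally, (8) gives $M\cdot C_\ell=D\cdot C_\ell\ge s-1=\delta-1$. ∎

Inequality (9) and Lemma 6 give $\ell\le6k+2$. This proves Theorem A. ∎

## 4. Proof of Theorem B

We smooth all the singularities symplectically, as in [ES] and [ReU, §2].

Let $w\in W$ be a singularity $\frac1{dn^2}(1,dna-1)$. Take a $\mathbb Q$-Gorenstein smoothing $\{W_t\}$ of $W$, or the constant family if $W$ has only T-singularities. Embed the family in projective space by a relatively very ample multiple $\mu K$ of the canonical class. Let $\omega$ be the Fubini–Study form, normalized to represent $1/\mu$ times the hyperplane class.

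Choose a small round ball $U$ about $w$. By Gray stability, for small $t\ne0$ the intersection $W_t\cap\partial U$ is contactomorphic to the link of $w$. Remove from $W_t$ its intersections with $U$ and with small balls about any other singular points. The result $X^\circ$ is a compact symplectic manifold with $[\omega]=K$. Its boundary is concave and is a union of links of T-singularities.

Glue in the Milnor fibres of the $\mathbb Q$-Gorenstein smoothings of these singularities. This gives a closed symplectic manifold $X$. On each glued piece, the form is exact and the canonical class is torsion. The links are rational homology spheres, so Mayer–Vietoris gives $[\omega]=K_X$. Moreover, $K_X$ and $K_{W_t}$ are rationally the extensions by zero of the same class in $H^2(X^\circ,\partial X^\circ;\mathbb Q)$. Hence
$$K_X^2=K_{W_t}^2=K_W^2 .$$

The Milnor fibre glued in at $w$ is a bounded part of
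$$\Big\{xy=\prod_{i=1}^d(z^n-\lambda_i)\Big\}\Big/\mathbb Z_n ,$$
where the weights are $(1,-1,a)$ and the $\lambda_i$ are small, distinct and nonzero. Take $\lambda_1$ much smaller than the others. The part near the origin is then a Milnor fibre $B_{n,a}$ of the Wahl singularity obtained when $\lambda_1=0$.

For $d\ge2$, the chain of $w$ arises from the chain $[3,2,\dots,2,3]$ of length $d$ by the same operations that produce this Wahl chain from $[4]$ [KSB, Proposition 3.11]. So for every $d$ the Wahl chain has length $r-d+1$. Theorem A gives $r-d+1\le6K_W^2+2$.

By (1), the index of $w$ satisfies $n\le f_{6K_W^2+4}$. If $W$ is normal, any singularity that is not a T-singularity is strictly log canonical, and so has index at most $6$ [KSB]. ∎

## 5. Proof of Theorem C

Fix $k\in\{1,2,3,4\}$. The proof of Theorem A shows that equality requires $M^2=0$. We will arrange that $M$ is $k$ times the fibre of a ruling.

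### Two rational bisections with high contact

Let $\Sigma$ be an elliptic curve and $\eta\in\Sigma$ a point of order two. Let $z,y:\Sigma\to\mathbb P^1$ be the quotients by the commuting involutions $u\mapsto-u$ and $u\mapsto\eta-u$, respectively. Let $x$ be the quotient by the group they generate. Then
$$x=\varphi\circ z=\psi\circ y,$$
where $\varphi$ and $\psi$ have degree two. Their branch loci are disjoint, because no point is fixed by both involutions. The map $(z,y)$ identifies $\Sigma$ with the smooth curve $\{\varphi(z)=\psi(y)\}$ of bidegree $(2,2)$.

Choose a divisor
$$\mathfrak d=(4k-2)\,p+q_1+\dots+q_{8-2k}$$
on $\Sigma$ with the following two properties.

- Its sum in the group law is $\eta$.
- The points $x(p),x(q_1),\dots,x(q_{8-2k})$ are distinct and are not branch values of $x$.

For $k\le3$, a general divisor of this form with sum $\eta$ works. For $k=4$, take any $p$ with $14p=\eta$ and $4p\ne0$.

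The bundle $\mathcal O(k+2,1)|_\Sigma$ has degree $2k+6$ and sum $\eta$, so it is $\mathcal O_\Sigma(\mathfrak d)$. Restriction of sections of $\mathcal O(k+2,1)$ to $\Sigma$ is injective, and both spaces have dimension $2k+6$. Thus $\mathfrak d$ is cut out by a curve of bidegree $(k+2,1)$. Since $\mathfrak d$ contains no fibre of $z$, this curve is the graph $y=h(z)$ of a map of degree $k+2$.

On $Q=\mathbb P^1_x\times\mathbb P^1_y$, let $\Gamma=\{x=\psi(y)\}$. Let $T$ be the image of $\nu=(\varphi,h):\mathbb P^1_z\to Q$. By construction $\nu^*\Gamma=z_*\mathfrak d$.

For each $u$ in the support of $\mathfrak d$, exactly one of the two points of $\varphi^{-1}(x(u))$ maps into $\Gamma$. So $\nu$ is birational onto $T$. Also, each of $T$ and $\Gamma$ meets the fibre over $x(u)$ transversally at two smooth points, and they share exactly one of these points. In the fibre $F_0$ over $x(p)$, their order of contact at the shared point is $4k-2$.

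Let $F$ and $H$ be the classes of $\{x=\text{const}\}$ and $\{y=\text{const}\}$. Then $\Gamma\sim2H+F$ and $T\sim2H+(k+2)F$. Hence
$$\Gamma^2=4,\qquad T^2=4k+8,\qquad\Gamma\cdot T=2k+6,\qquad p_a(T)=k+1,$$
and
$$2K_Q+\Gamma+T+F_0\sim kF. \tag{10}$$
The singular points of $T$ lie off $\Gamma\cup F_0$. They have multiplicity two, because $T\cdot F=2$.

### The chain

Perform the following blow-ups, keeping the same names for strict transforms.

1. Blow up intersection points of $\Gamma$ and $T$ until these curves are disjoint. This takes $2k+6$ blow-ups. The fibre over $x(p)$ becomes a chain $F_0,G_1,\dots,G_{4k-2}$ with squares $-1,-2,\dots,-2,-1$. Each of $\Gamma$ and $T$ meets each end of this chain once.
2. Blow up $T\cap F_0$ and $\Gamma\cap G_{4k-2}$.
3. Resolve $T$ by $k+1$ blow-ups at double points.

On the resulting surface $S$ we have
$$\Gamma^2=4-(2k+6)-1=-(2k+3),$$
$$T^2=4k+8-(2k+6)-1-4(k+1)=-(2k+3).$$
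So
$$B=\Gamma+F_0+G_1+\dots+G_{4k-2}+T$$
is a chain $[2k+3,2,\dots,2,2k+3]$ with $4k-1$ entries equal to $2$.

Follow the divisor $\Gamma+T+F_0$ through the blow-ups. Each centre either has multiplicity three and its exceptional curve is included in $B$, or has multiplicity two and its exceptional curve is not included. In both cases the class in (10) is pulled back. Therefore
$$2K_S+B\sim kF. \tag{11}$$

We claim that some $(-1)$-curve $R$ meets one end of $B$ transversally at two points and misses the rest of $B$. Consider a fibre of $Q$ through a singular point of $T$. If $\psi$ is unbranched there, take $R$ to be the strict transform of this fibre, which meets $\Gamma$ twice. Otherwise $\varphi$ is unbranched there, so the singular point has two smooth branches. Take $R$ to be the last exceptional curve over it, which meets $T$ twice.

Let $B_1$ be the end of $B$ met by $R$, and put $s=2k+1$. Blow up one point of $R\cap B_1$. Then, $s-1$ more times, blow up the point where $B_1$ meets the newest exceptional curve. Call the resulting surface $Y$, and the last exceptional curve $E$.

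The first $s-1$ of these exceptional curves, together with $R$, form a chain of $s$ curves of square $-2$ attached to $B_1$. Now $B_1^2=-(4k+4)$. Together with $B$ they form the chain $C_1,\dots,C_\ell$ of Theorem C, with $\ell=6k+2$. The curve $E$ meets $C_1$ and $C_{s+1}=B_1$.

This is a Wahl chain: it arises from $[4]$ by applying operation R $4k$ times and then operation L $2k+1$ times. In particular,
$$n=(2k+1)(4k+3),\qquad(t_{s+1},\dots,t_\ell)=(1,2,\dots,4k+1).$$

### Ampleness

We have made $(2k+6)+2+(k+1)+(2k+1)=5k+10$ blow-ups, so $K_Y^2=-5k-2$. As in (3), the class $P=K_Y+\sum\alpha_iC_i$ has
$$P^2=K_Y^2+\ell=k .$$

The last $s$ centres were smooth points of $B$. By (11), $2K_Y+B\sim kF+\Theta$, where $\Theta$ is effective and supported on $E\cup C_1\cup\dots\cup C_s$. Thus
$$P\equiv\tfrac12(kF+\Theta)+\Big(\sum\alpha_iC_i-\tfrac12B\Big).$$
Since $4k+1<n/2$, the last divisor has positive coefficient on every $C_i$. We have $P\cdot C_i=0$ and
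$$P\cdot E=-1+\alpha_1+\alpha_{s+1}=4k/n>0 .$$
Any other curve pairs nonnegatively with $P$, and positively if it meets the chain.

So $P$ is nef and big. The curves outside the chain that are orthogonal to $P$ are disjoint from the chain and are $K_Y$-trivial. By the Hodge index theorem and adjunction, they form ADE configurations. Contract them and the chain, using Artin's criterion. We obtain a projective surface $W_0$ with one Wahl singularity and possibly some Du Val points. Its canonical class pulls back to $P$, so it has square $k$ and is ample by the Nakai–Moishezon criterion.

### Smoothability

Let $\Delta$ be the reduced exceptional divisor of $Y\to W_0$. Its horizontal part is $\Gamma+T$, which meets a general fibre $F$ in four points. There is an exact sequence
$$0\to\mathcal O_F\to\Omega^1_Y(\log\Delta)|_F\to\Omega^1_F(\log(\Delta\cap F))\cong\mathcal O_F(2)\to0 .$$
Its extension class is the Kodaira–Spencer class of this family of four-pointed rational curves.

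On $Q$, exactly two of the four points collide over $x(p)$. Their cross-ratio is therefore nonconstant, and the extension is nonsplit for general $F$. Its middle term is then $\mathcal O_F(1)^{\oplus2}$. Since $K_Y\cdot F=-2$, the bundle $\Omega_Y^1(\log\Delta)\otimes K_Y$ restricts to $\mathcal O_F(-1)^{\oplus 2}$, so it has no nonzero global section. Serre duality gives
$$H^2(Y,T_Y(-\log\Delta))=0 .$$

By [LP, Theorem 2], this implies $H^2(W_0,T_{W_0})=0$. Hence any local deformations of the singularities of $W_0$ are induced by a global deformation (see also [ReU, §4]).

Smooth the Du Val points, if there are any, and keep the Wahl point. The resulting surface $W$ has $K_W$ ample and $K_W^2=k$. It is rational by simultaneous resolution. It is $\mathbb Q$-Gorenstein smoothable, because the Wahl point can be smoothed independently of the other points.

Finally, the construction of §4 applied to $W$ gives a symplectic manifold attaining equality in Theorem A. ∎

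## References

[A] V. Alexeev, *Boundedness and $K^2$ for log surfaces*, Internat. J. Math. 5 (1994).

[AM] V. Alexeev, S. Mori, *Bounding singular surfaces of general type*, in Algebra, Arithmetic and Geometry with Applications, Springer, 2004.

[C] W. Chen, *On the orders of periodic diffeomorphisms of 4-manifolds*, Duke Math. J. 156 (2011).

[ES] J. D. Evans, I. Smith, *Bounds on Wahl singularities from symplectic topology*, Algebr. Geom. 7 (2020); arXiv:1708.02268.

[FRU] F. Figueroa, J. Rana, G. Urzúa, *Optimal bounds for many T-singularities in stable surfaces*, arXiv:2308.05624.

[Kh] T. Khodorovskiy, *Bounds on embeddings of rational homology balls in symplectic 4-manifolds*, arXiv:1307.4321.

[KM] N. Mohan Kumar, M. P. Murthy, *Curves with negative self-intersection on rational surfaces*, J. Math. Kyoto Univ. 22 (1982/83).

[KSB] J. Kollár, N. I. Shepherd-Barron, *Threefolds and deformations of surface singularities*, Invent. Math. 91 (1988).

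[L] Y. Lee, *Numerical bounds for degenerations of surfaces of general type*, Internat. J. Math. 10 (1999).

[LL1] T.-J. Li, A.-K. Liu, *General wall crossing formula*, Math. Res. Lett. 2 (1995).

[LL2] T.-J. Li, A.-K. Liu, *The equivalence between SW and Gr in the case where $b^+=1$*, Int. Math. Res. Not. (1999).

[LL3] T.-J. Li, A.-K. Liu, *Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$*, J. Differential Geom. 58 (2001).

[LP] Y. Lee, J. Park, *A simply connected surface of general type with $p_g=0$ and $K^2=2$*, Invent. Math. 170 (2007).

[MS] D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, 2nd ed., AMS, 2012.

[ReU] J. Reyes, G. Urzúa, *Exotic surfaces*, arXiv:2211.13163.

[RU] J. Rana, G. Urzúa, *Optimal bounds for T-singularities in stable surfaces*, Adv. Math. 345 (2019); arXiv:1708.02278.

[SU] A. Stern, G. Urzúa, *KSBA surfaces with elliptic quotient singularities, $\pi_1=1$, $p_g=0$, and $K^2=1,2$*, arXiv:1409.4985.

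[T] C. H. Taubes, *SW ⇒ Gr: from the Seiberg–Witten equations to pseudo-holomorphic curves*, J. Amer. Math. Soc. 9 (1996).

[Z] W. Zhang, *The curve cone of almost complex 4-manifolds*, Proc. Lond. Math. Soc. 115 (2017); arXiv:1501.06744.
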